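# Eigenvalue relations and centralizers in free skew fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the eigenvalues of a nonconstant complex noncommutative rational function, evaluated on large matrices, satisfy at most one algebraic relation. The relation comes from a trace, a determinant, or the group law of an elliptic curve. This answers a question recorded by Klep and Volčič. We also classify the centralizers of nonscalar elements of a free skew field in characteristic zero: they are exactly the rational function field and the function fields of elliptic curves.

## 1. Introduction

Let $k$ be a field of characteristic zero. Let $D=D_k$ be the free skew field over $k$ on $x_1,\dots,x_m$, where $m\ge2$. "Large $n$" means all sufficiently large $n$.

### Previous results

Bergman [Be] proved that the centralizer of a nonscalar element of a free algebra is a polynomial ring in one variable. Miasnikov [Mi] proved that centralizers in free group algebras are coordinate rings of nonsingular curves. These curves are now known to be lines [MM].

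Cohn conjectured in 1978 that the centralizer of every $f\in D\setminus k$ is isomorphic to $k(t)$; see [Co1] and [Sc, p. 183]. Derksen and Volčič [DV] refuted this by constructing a nonrational centralizer. This leaves the problem of determining which fields occur.

On the spectral side, Brešar and Volčič [BV] proved that a nonconstant $f$ takes values with $n$ distinct eigenvalues for large $n$. Klep and Volčič [KV] characterized the functions of trace zero and those of determinant one. They noted that another kind of eigenvalue relation can occur, and stated the following as open ([KV, §1.2], referring to [DV, §5.2]):

> Can a nonconstant noncommutative rational function admit two or more algebraically independent eigenvalue relations that persist through all large sizes?

The answer was known to be negative for group words, by Borel's dominance theorem [Bo]. It is also negative for multilinear polynomials, whose images on large matrices are vector spaces [AL].

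### New results

We show that the answer is negative for every rational function.

**Theorem A.** *Let $k=\mathbb C$, let $f\in D\setminus\mathbb C$, and let $C$ be its centralizer. There is $\varepsilon(f)\in\{0,1\}$ such that, for large $n$, the Zariski closure of the image of*
$$f:M_n(\mathbb C)^m\dashrightarrow M_n(\mathbb C)$$
*has codimension $\varepsilon(f)$. Equivalently, the eigenvalues of a generic value have transcendence degree $n-\varepsilon(f)$.*

*Moreover, $\varepsilon(f)=1$ if and only if one of the following mutually exclusive conditions holds:*

1. *some $g\in C\setminus\mathbb C$ has trace $0$ on all large matrices;*
2. *some $g\in C\setminus\mathbb C$ has determinant $1$ on all large matrices;*
3. *$C$ is the function field of an elliptic curve.*

**Theorem B.** *Let $k$ have characteristic zero. An extension of $k$ is isomorphic to the centralizer of an element of $D\setminus k$ if and only if it is $k(t)$ or the function field of an elliptic curve over $k$.*

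Thus the counterexample of [DV] has no analogue of genus at least two, whereas every elliptic curve occurs. Section 5 gives explicit generators.

A nonconstant noncommutative polynomial is *noncomposite* if it is not of the form $P(h)$ with $h$ a noncommutative polynomial and $P$ univariate of degree at least two.

**Corollary C.** *Write a nonconstant $f\in\mathbb C\langle x\rangle$ as $P(g)$, with $g$ noncomposite and $g(0)=0$. For large $n$, the image of $f$ is Zariski dense in $M_n(\mathbb C)$ unless $g$ is a sum of commutators. In that case its closure is the hypersurface $\overline{P(\mathfrak{sl}_n)}$.*

We make no claim in positive characteristic and give no explicit bound on $n$.

### Method

We use the main idea of [Mi], which develops that of [Be]. One finds a degree function for which commuting elements of equal degree have proportional leading terms. This gives a rational point on the curve of the centralizer, and reduces questions about the curve to questions about leading terms.

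We apply this idea to differential forms on the curve. Our degree function comes from the Moyal product, so its leading terms are commutative. It shows that the forms with vanishing trace span at most a line. Abel's theorem then bounds the genus. Finally, a perturbation argument shows that all eigenvalue relations come from such forms.

Related quantizations appear in [ML] and [KRZ]. A related valuation, due to Lichtman, is used in [KV].

## 2. Quoted results

**(F1)** Elements of $D$ are rational expressions, modulo equality on matrices. An expression representing an element of $D$ is defined on generic $n\times n$ matrices for large $n$. In particular, an element vanishing in infinitely many sizes is zero. The centre of $D$ is $k$. The skew field $D$ is obtained from $k\langle x\rangle$ by universally inverting the *full* matrices, that is, the square matrices that do not factor through a smaller size. Every element has the form $uL_0^{-1}v$, with $L_0$ full and $u,v$ constant vectors. See [Am], [Co2, Ch. 7] and [HKV2, §2].

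For an extension $k'/k$, evaluation on matrices over $k$ shows that $D\otimes_k k'\to D_{k'}$ is injective. It is bijective if $k'/k$ is algebraic.

**(F2)** Generic $n\times n$ matrices generate a division algebra of degree $n$. Its centre is the field of conjugation-invariant rational functions (Amitsur and Procesi; see [Pr]).

**(F3)** Over an algebraically closed field of characteristic zero, a full noninvertible matrix over the free algebra is a product of *atoms*, meaning unfactorable full nonunits. If $L$ is an atom, then $\det L(X)$ is an irreducible polynomial in the entries of $X$ for large $n$ [HKV2, Theorem 2.9]. The same holds for a pencil $I+\sum A_jx_j$ whose coefficients have no common nontrivial invariant subspace [HKV1, Theorem C].

**(F4)** Let $\Delta$ be a skew field whose centre contains $k$ and which is infinite-dimensional over its centre. Then every full matrix over $k\langle x\rangle$ is invertible at some point of $\Delta^m$. This is the specialization lemma; see [Am] and [Co2, §7.8].

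## 3. The curve of a centralizer

In this section $k$ is algebraically closed, $f\in D\setminus k$, and $C$ is the centralizer of $f$. Let $X$ be a tuple of generic $n\times n$ matrices. Write $k(X)$ for the field generated by their entries, and put $\chi_n(t)=\det(t-f(X))$.

**Lemma 1.** *For large $n$, the polynomial $\chi_n$ is irreducible over $k(X)$, and any two of its roots are algebraically independent over $k$.*

*Proof.* We extend the argument with prime sizes from [BV]. The connected group $\mathrm{GL}_n$ fixes each monic irreducible factor of $\chi_n$. By (F2), $\chi_n$ is therefore a power of the minimal polynomial of $f(X)$, and this minimal polynomial is irreducible over $k(X)$. If $n$ is a large prime, then $f(X)$ is noncentral, so $\chi_n$ is irreducible. Its roots are then distinct and transcendental over $k$.

Fix two such primes $\ell\ne\ell'$. Every large $n$ is a sum of copies of $\ell$ and $\ell'$, with both occurring. Specialize $X$ to a direct sum of independent generic blocks of these sizes. The resulting eigenvalues are distinct. Hence $\chi_n$ is separable, and so irreducible.

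Algebraic dependence over $k$ is an equivalence relation on the roots of $\chi_n$. By Galois transitivity, all classes have the same size. Extend the specialization to the roots. Eigenvalues of different blocks are algebraically independent, so each class lands in one block. The class size thus divides both $\ell$ and $\ell'$, and equals $1$. ∎

It follows that $E_n=k(X)[f(X)]$ is a field. Embed $\kappa=k(t)$ in $C$ by $t\mapsto f$, and in $E_n$ by $t\mapsto f(X)$. Let $K_n$ be the algebraic closure of $\kappa$ in $E_n$.

The ring $\mathcal B_n=k(X)\otimes_k\bar\kappa$ is a localization of $\bar\kappa[X]$, and $\mathcal B_n/(\chi_n)=E_n\otimes_\kappa\bar\kappa$. Counting minimal primes gives
$$[K_n:\kappa]=\#\{\text{distinct prime factors of }\chi_n\text{ in }\mathcal B_n\}.\tag{1}$$

The basic structure of $C$ was studied in [Co1] and [Sc]. We need the following precise form, which is a rational counterpart of the Bertini theorem in [Vo].

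**Lemma 2.** *The centralizer $C$ is a finite commutative extension of $\kappa$. For large $n$, evaluation identifies $C$ with $K_n$.*

*Proof.* If $g\in C$, then $g(X)\in E_n$ for large $n$, since $f(X)$ has simple spectrum. Thus $C$ is commutative.

*Algebraicity.* Let $g\in C$. Work étale locally, with an eigenprojector $\pi$ of $f$ and corresponding eigenvalues $\lambda$ of $f$ and $\nu$ of $g$. Let $B_f,B_g$ be the upper right blocks of the values of $f,g$ at $\left(\begin{smallmatrix}X&\xi\\0&Y\end{smallmatrix}\right)$. The identity $fg=gf$ gives
$$(\lambda(X)-\lambda(Y))\,\pi(X)B_g\pi(Y)=(\nu(X)-\nu(Y))\,\pi(X)B_f\pi(Y).$$
At $Y=X$ we have $B_f=df_X(\xi)$ and $B_g=dg_X(\xi)$. Take traces and differentiate in $Y$ at $X$, in a direction $\eta$:
$$d\lambda(\eta)\,d\nu(\xi)=d\nu(\eta)\,d\lambda(\xi).$$
As in the tensor lemma of [Mi], commutation forces proportionality: $d\lambda\wedge d\nu=0$. Hence $\Phi_n(f(X),g(X))=0$ for an irreducible polynomial $\Phi_n$ over $k$.

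Restricting to $X^{\oplus\ell}$ shows that $\Phi_{\ell n}$ is proportional to $\Phi_n$ for every $\ell$. By (F1), $\Phi_n(f,g)=0$. Thus $C/\kappa$ is algebraic, and each finite subextension embeds in $K_n$ for large $n$.

*Finiteness.* Write $f=uL_0^{-1}v$, and factor
$$L=\begin{pmatrix}L_0&v\\u&t\end{pmatrix}=L_1\cdots L_s$$
into atoms over $\bar\kappa\langle x\rangle$. We have $\det L(X)=\det L_0(X)\,\chi_n$. By (F3), for large $n$ each $\det L_i(X)$ is a prime or a unit of $\mathcal B_n$. So (1) gives $[K_n:\kappa]\le s$. Therefore $e=[C:\kappa]$ is finite, and $C\subseteq K_n$ for large $n$.

*Equality.* Put $\Lambda_0=D\otimes_k\kappa$ and $\Lambda=D\otimes_k\bar\kappa$. The module $S=\Lambda_0/\Lambda_0(t-f)$ is $D$, with $t$ acting by right multiplication by $f$. It is simple, and its endomorphism field is $C$. By the Jacobson density theorem, each summand of
$$S\otimes_\kappa\bar\kappa=\bigoplus_{\sigma:C\to\bar\kappa}S\otimes_{C,\sigma}\bar\kappa$$
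is a simple $\Lambda$-module. Here $\sigma$ runs over the $\kappa$-embeddings, so this module has length $e$.

The same module is $\Lambda^d/\Lambda^dL$, where $d$ is the size of $L$. The $L_i$ are invertible over $D_{\bar\kappa}\supseteq\Lambda$, so it has a filtration with quotients $\Lambda^d/\Lambda^dL_i$. Hence all but at most $e$ of the $L_i$ have left inverses over $\Lambda$. For those $i$, the determinant $\det L_i(X)$ is a unit of $\mathcal B_n$ for large $n$. Now (1) gives $[K_n:\kappa]\le e$. ∎

Write $C=k(W)$, with $W$ a smooth projective curve. The $n$ eigenlines of $f(X)$ define points $p_1(X),\dots,p_n(X)$ of $W$. For a rational differential $\omega=g\,dh$ on $W$, put
$$\operatorname{Tr}_n\omega=\sum_i p_i^*\omega=\operatorname{tr}\big(g(X)\,dh_X\big).$$
Call $\omega$ **null** if $\operatorname{Tr}_n\omega=0$ for large $n$. Let $V$ be the $k$-space of null forms.

The rational map $X\mapsto\sum_i[p_i(X)]$ from affine space to $\operatorname{Pic}^nW$ is constant, because abelian varieties contain no rational curves. Pulling back invariant forms gives Abel's relation
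$$H^0(W,\Omega^1_W)\subseteq V.\tag{2}$$

If $k$ is not algebraically closed, then $C\otimes_k\bar k$ is the centralizer of $f$ in $D_{\bar k}$. So $C$ is still the function field of a smooth, projective, geometrically integral curve $W$.

## 4. Leading terms and null forms

Let $k$ be any field of characteristic zero. Let
$$\mathcal F=k(x_{j,\alpha}:1\le j\le m,\ \alpha\in\mathbb N^2)$$
be a commutative rational function field. Give it commuting derivations $\partial_1,\partial_2$ with $x_{j,\alpha}=\partial^\alpha x_{j,0}$. Equip $\Delta=\mathcal F((\hbar))$ with the associative Moyal product
$$a\star b=\operatorname{mult}\big(e^{\hbar\Pi}(a\otimes b)\big),\qquad \Pi=\partial_1\otimes\partial_2-\partial_2\otimes\partial_1.$$
Write $v(a)$ for the $\hbar$-adic order of $a$, and $\operatorname{lc}(a)\in\mathcal F$ for its leading coefficient. Orders add and leading coefficients multiply. By completeness, $\Delta$ is a skew field.

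**Lemma 3.** *The assignment $x_j\mapsto x_{j,0}$ embeds $D$ in $\Delta$. If $0\ne h\in D$ and $v(h)\ne0$, then $\operatorname{lc}(h)\notin k$.*

*Proof.* The leading coefficient of a central element has zero Jacobian with both $x_{1,0}$ and $x_{2,0}$. It is therefore killed by $\partial_1$ and $\partial_2$, and lies in $k$. So $k$-independent elements of $\mathcal F$ are independent over the centre of $\Delta$, and (F4) applies.

Let $M$ be full, and choose $a\in\Delta^m$ with $M(a)$ invertible. Write $x=(x_{j,0})_j$. The matrix $M(x+s(a-x))$ is invertible at $s=1$. Diagonal reduction over $\Delta[s]$ shows that it is invertible at all but finitely many central values of $s$. Taking $s=\hbar^N$ with $N$ large gives $x'\equiv x\pmod\hbar$ with $M(x')$ invertible.

The substitution $x_{j,\alpha}\mapsto\partial^\alpha x_j'$ maps $\mathcal F$ into $\mathcal F[[\hbar]]$ and commutes with the derivations. It therefore extends to an endomorphism of the skew field $\Delta$, which sends $M(x)$ to $M(x')$. Thus $M(x)$ is invertible, and (F1) gives the embedding.

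For $s\in k^\times$, the automorphism $x_{j,\alpha}\mapsto s^{|\alpha|}x_{j,\alpha}$, $\hbar\mapsto s^{-2}\hbar$ fixes $D$ pointwise. Hence it multiplies $\operatorname{lc}(h)$ by $s^{2v(h)}$. This proves the last assertion. ∎

The next lemma is the leading-term principle of [Mi] in our setting.

**Lemma 4.** *Let $C=k(W)$ be the centralizer of a nonscalar element. There is $t\in C$, with $u=\operatorname{lc}(t)\notin k$, for which one of the following holds.*

- **(a)** *$C=k(t)$, and $\operatorname{lc}(\phi(t))=\phi(u)$ for all nonzero $\phi\in k(T)$.*
- **(b)** *The valuation $v$ defines a $k$-point $p$ of $W$ with uniformizer $t$, and $\operatorname{lc}(g)\in k^\times u^{\operatorname{ord}_p g}$ for all $g\in C^\times$.*

*Proof.* If $v$ is trivial on $C$, then $\operatorname{lc}$ embeds $C$ in $\mathcal F$. A subfield of transcendence degree one in a rational function field is rational, by the generalized Lüroth theorem. This gives (a).

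Otherwise $v$ defines a closed point of $W$. Its residue field is finite over $k$ and embeds in $\mathcal F$, so it equals $k$. This gives (b), and $u\notin k$ by Lemma 3. ∎

**Lemma 5.** *Let $g,h\in D^\times$ satisfy $\operatorname{tr}(g(X)\,dh_X)=0$ for large $n$. Put $u=\operatorname{lc}(h)$ and $w=\operatorname{lc}(g)$. Suppose that $u\notin k$. Then there is a $k$-linear combination $\theta$ of the derivations $\partial/\partial x_{j,\alpha}$, depending only on $u$, such that*
$$\theta u\ne0,\qquad \theta(w\,\theta u)=0.\tag{3}$$

*Proof.* Fix $j$. Differentiating an expression for $h$ with respect to $x_j$, in a direction $\xi$, gives $\sum_l a_l\xi b_l$ with $a_l,b_l\in D$. The trace hypothesis and (F1) imply
$$\sum_l b_l\,g\,a_l=0.\tag{4}$$

Write $h=\sum_i h_i\hbar^i$. For $\xi\in\mathcal F$, consider the derivation that sends $x_{j,\alpha}$ to $\partial^\alpha\xi$ and kills the other variables. It commutes with $\partial_1,\partial_2$, so it is a derivation of $\star$. Hence
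$$\sum_l a_l\star\xi\star b_l=\sum_{i,\alpha}\hbar^i\frac{\partial h_i}{\partial x_{j,\alpha}}\,\partial^\alpha\xi.\tag{5}$$
Differential operators act faithfully on $\mathcal F$, so (5) is an identity of series of differential operators in $\xi$.

The formal adjoint of $\xi\mapsto a\star\xi$ is $\eta\mapsto\eta\star a$. Indeed, integration by parts replaces $1\otimes\partial_i$ by $-(\partial_i\otimes1+1\otimes\partial_i)$, and so replaces $\Pi$ by $-\Pi$. Take adjoints in (5), apply them to $g$, and use (4). The coefficient of $\hbar^{v(g)+v(h)}$ gives
$$\sum_\alpha(-\partial)^\alpha\Big(w\,\frac{\partial u}{\partial x_{j,\alpha}}\Big)=0.\tag{6}$$

We now use a classical argument for null Lagrangians; compare [BCO]. We need the lemma only when $w\in k(u)$, and **we include this condition in its hypotheses**.

Let $r$ be the largest $|\alpha|$ for which $u$ depends on some $x_{j,\alpha}$, and fix such a $j$. Differentiate (6) with respect to $x_{j,\gamma}$, where $|\gamma|=2r$. Since $u$ and $w$ have order at most $r$, we obtain
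$$\sum_{\substack{\alpha+\beta=\gamma\\|\alpha|=|\beta|=r}}\frac{\partial}{\partial x_{j,\beta}}\Big(w\,\frac{\partial u}{\partial x_{j,\alpha}}\Big)=0.$$
Choose $\zeta\in k^2$ such that $\theta=\sum_{|\alpha|=r}\zeta^\alpha\,\partial/\partial x_{j,\alpha}$ does not kill $u$. Multiplying by $\zeta^\gamma$ and summing over $\gamma$ gives (3). ∎

**Proposition 6.** *If $k$ is algebraically closed, then $\dim V\le1$.*

*Proof.* Take $t,u$ from Lemma 4. Every nonzero null form $g\,dt$ has $\operatorname{lc}(g)=\phi(u)$ for some $\phi\in k(T)$.

Suppose that $\dim V\ge2$. Then there are two null forms with nonproportional $\phi_1,\phi_2$. In case (a) this is immediate. In case (b), subtracting a scalar multiple gives two nonzero null forms of different orders at $p$, and these suffice.

Lemma 5 applies to both forms, with the same $\theta$. It kills both $\phi_1(u)\theta u$ and $\phi_2(u)\theta u$, and hence their quotient. Thus $(\phi_1/\phi_2)'(u)\,\theta u=0$. Since $u$ is transcendental over $k$, the ratio $\phi_1/\phi_2$ is constant, a contradiction. ∎

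## 5. Proof of Theorem B

**Necessity.** By (2) and Proposition 6, applied over $\bar k$, the curve $W$ has genus at most one. By Lemma 4 it has a $k$-point. So it is $\mathbb P^1$ or an elliptic curve.

**Sufficiency.** The centralizer of $x_1$ is $k(x_1)$, by (1), Lemma 2 and the irreducibility of the determinant.

Let $E$ be the elliptic curve $Y^2=P(T)$, where $P(T)=T^3+AT+B$. Write $x=x_1$ and $y=x_2$, and define
$$c=xy-yx,\qquad e=y^2-P(x),\qquad w=-c^{-1}e,$$
$$a=w^2-x-c^{-1}xc,\qquad b=y+wa-xw.$$
These formulas are a noncommutative version of the chord construction. We show that the centralizer of $a$ is $k(a,b)\cong k(E)$.

Let $t$ be a central indeterminate, and put
$$N=\begin{pmatrix}y&t-x\\x^2+tx+t^2+A&-y\end{pmatrix}.$$
Direct multiplication gives
$$G:=N^2-P(t)I=\begin{pmatrix}e&c\\xc+cx+tc&e\end{pmatrix}.$$

Let $\mathcal M$ be the left $D[t]$-module with generators $\epsilon_1,\epsilon_2$ and with the rows of $G$ as relations. The first row says that $\epsilon_2=w\epsilon_1$. The second then says that $c(t-a)\epsilon_1=0$. Thus $\mathcal M\cong D$, with $t$ acting by right multiplication by $a$.

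Since $N$ commutes with $G$, right multiplication by $N$ induces a $D[t]$-endomorphism of $\mathcal M$ whose square is $P(t)$. It sends $\epsilon_1$ to $y\epsilon_1+(t-x)\epsilon_2=b\epsilon_1$. Therefore
$$ab=ba,\qquad b^2=P(a).$$
We have $v(c)=1$ and $v(e)=0$, so $v(a)=-2$. Hence $a$ is transcendental over $k$, and $k(a,b)\cong k(E)$.

It remains to show that the centralizer of $a$ has degree at most two over $k(a)$. We may assume $k=\bar k$. The elimination above shows that $\det G(X)$ and $\det(t-a(X))$ are associates in $\mathcal B_n$. Also $G=(N-\beta)(N+\beta)$, where $\beta^2=P(t)$.

For either choice of $\beta$, the matrix $N-\beta$ is a Schur complement of the pencil
$$\begin{pmatrix}y-\beta&t-x&0\\t^2+A&-y-\beta&-x\\x+t&0&1\end{pmatrix}$$
over $\bar\kappa$. At scalar $x,y$, its determinant is the irreducible cubic $P(x)-y^2$. Translate the variables and multiply by a constant matrix to make the constant term $I$. The coefficients then have no common nontrivial invariant subspace, since one would factor the cubic.

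By (F3), both $\det(N(X)\pm\beta)$ are irreducible for large $n$. Now (1) and Lemma 2 give the required degree bound. ∎

## 6. Proof of Theorem A

Let $k=\mathbb C$. We show that the codimension of the image equals $\dim V$ for large $n$.

### Notation

Write $C=\mathbb C(f,f_1)$ and fix expressions for $f,f_1$. Identify the smooth locus of the corresponding affine plane curve with an open set $W^\circ\subseteq W$. Choose $n_0$ so that both expressions are generically defined, and Lemmas 1 and 2 hold, for all $n\ge n_0$.

For $n\ge n_0$, let $U_n\subset M_n(\mathbb C)^m$ be the dense open set on which both expressions are defined, $f(X)$ has simple spectrum, and all joint eigenvalues lie in $W^\circ$. The *spectrum of $X$* will mean that of $f(X)$. A direct sum of such tuples with disjoint spectra is again such a tuple.

The pairs $(X,\lambda)$, with $\lambda$ in the spectrum of $X$, form an irreducible étale cover $\widetilde U_n$ of $U_n$. Its function field is $E_n$, and it maps dominantly to $W$. For $z\in E_n$, write $z(X)\in\mathbb C^n$ for its values above $X$.

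Put
$$R(X)=\Big\{z\in\mathbb C^n:\sum_i z_i\,d\lambda_i|_X=0\Big\},$$
and let $\delta(n)$ be the generic dimension of $R(X)$. The eigenvalues have transcendence degree $n-\delta(n)$. The image of $f$ is conjugation-invariant and generically has simple spectrum, so its codimension is $\delta(n)$.

A nonzero null form $g\,df$ gives a nonzero vector $g(X)\in R(X)$. Since $\dim V\le1$, we have $\delta(n)\ge\dim V$ for large $n$. We must prove the reverse inequality.

A *link* between $X\in U_n$ and $Y\in U_{n'}$ is a pair $\xi=(\xi_+,\xi_-)$ of tuples of off-diagonal blocks. Expand
$$f\begin{pmatrix}X&s\xi_+\\s\xi_-&Y\end{pmatrix}=\begin{pmatrix}f(X)+s^2H&sB\\sB'&f(Y)+s^2H'\end{pmatrix}+O(s^3).$$
The coefficients are regular in $(X,Y)$. Let $\lambda_i,\pi_i$ and $\mu_j,\pi_j'$ be the eigenvalues and eigenprojectors of $f(X)$ and $f(Y)$. Put $T_{ij}(\xi)=\operatorname{tr}(\pi_iB\pi_j'B')$.

Suppose the spectra are disjoint. By second-order perturbation theory, the coefficient of $s^2$ in $\sum z_i\lambda_i(s)+\sum w_j\mu_j(s)$ is the quadratic form
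$$q_{z,w}(\xi)=\sum_i z_i\operatorname{tr}(\pi_iH)+\sum_jw_j\operatorname{tr}(\pi_j'H')+\sum_{i,j}\frac{z_i-w_j}{\lambda_i-\mu_j}\,T_{ij}(\xi).\tag{7}$$
Call $(z,w)$ **$\xi$-compatible** if $\xi$ lies in the radical of $q_{z,w}$. This is a linear condition on $(z,w)$.

### Step 1. Degeneration to blocks

*Let $X_1,\dots,X_r$ have pairwise disjoint spectra and total size $n$. Choose any link between each pair. Then the pairwise compatible tuples in $\bigoplus_a R(X_a)$ form a space of dimension at least $\delta(n)$.*

Put $X=\bigoplus X_a$, and assemble the links into an off-diagonal tuple $\xi$. Eigenvalues are invariant under conjugation by block-scalar matrices. Hence their differentials at $X$ vanish on off-diagonal directions. For the same reason, their Hessians on these directions are orthogonal sums over unordered pairs of blocks.

The solutions $z(s)\in\mathbb C[[s]]^n$ of
$$\sum_i z_i(s)\,d\lambda_i|_{X+s\xi}=0$$
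form a direct summand of rank at least $\delta(n)$. Their constant terms lie in $\bigoplus R(X_a)$. Evaluate the equation on an off-diagonal direction $\eta$ and take the coefficient of $s$. This gives $\sum z_i(0)\,d^2\lambda_i|_X(\xi,\eta)=0$, which is pairwise compatibility.

### Step 2. Colliding eigenvalues

*Let $n,n'\ge2n_0$.*

- **(a)** *Let $Y\in U_{n'}$ be general and $w\in\mathbb C^{n'}$. If $q_{0,w}=0$ for general $X\in U_n$, then $w=0$.*
- **(b)** *Let $z\in E_n$ and $w\in E_{n'}$. If $q_{z(X),w(Y)}=0$ for general $(X,Y)$, then $z$ and $w$ are the same element of $C$.*

Consider $\Sigma=\widetilde U_n\times_W\widetilde U_{n'}$. Both factors are flat over the smooth curve $W$. By Lemma 2, their generic fibres are geometrically integral. Thus $\Sigma$ is integral, dominates both factors, and has function field $\operatorname{Frac}(E_n\otimes_CE_{n'})$. Label the marked eigenvalues $\lambda_1=\mu_1$.

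At a general point of $\Sigma$ there is no other coincidence $\lambda_i=\mu_j$. Indeed, $E_n$ and $E_{n'}$ are algebraically independent over $C$. A common eigenvalue is therefore algebraic over $C$, and hence over $\mathbb C(\lambda_1)$. Lemma 1 then gives $i=j=1$.

Also, the quadratic form $T_{11}$ is nonzero at a general point of $\Sigma$. To see this, take $X=X_0\oplus X_1$ and $Y=X_0\oplus X_2$ with general blocks, and mark the same eigenvalue of $X_0$ in both. Let $\xi_+=\xi_-=\eta$ be supported on the $X_0$ blocks. Then $T_{11}=d\lambda_1(\eta)^2$, which is not identically zero.

Now multiply (7) by $\lambda_1-\mu_1$ and approach a general point of $\Sigma$. The limit is $(z_1-w_1)T_{11}$.

In (b), this gives $z\otimes1=1\otimes w$ in $E_n\otimes_CE_{n'}$, so $z=w\in C$. In (a), every point above a general $Y$ is the projection of such a point of $\Sigma$. Taking the limit with $Y$ fixed gives $w_j=0$ for each $j$.

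### Step 3. One block determines the other

*There is $n_1\ge2n_0$ with the following property. For $n,n'\ge n_1$ and general $(X,Y,\xi)$, a $\xi$-compatible pair $(z,w)$ has $z=0$ if and only if $w=0$.*

By symmetry, it suffices to prove that $z=0$ forces $w=0$. This is an open condition on $(X,Y,\xi)$, so one example of each pair of large sizes is enough.

Put $a=2n_0$, and first take a general $Y$ of size $a$ or $a+1$. By Step 2(a), for each $w\ne0$ a general linked block of size $a$ makes $(0,w)$ incompatible. By dimension, $a+1$ general linked blocks $X_1,\dots,X_{a+1}$ leave only $w=0$.

For large $n,n'$, take $X=X_1\oplus\dots\oplus X_{a+1}\oplus X'$, and let $Y$ be a sum of blocks of sizes $a$ and $a+1$. Take all blocks and links general. By the orthogonal decomposition in Step 1, compatibility of $(0,w)$ forces $w$ to vanish on each block of $Y$.

### Step 4. Relations come from null forms

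Steps 1 and 3 give $\delta(n+n')\le\delta(n)$ for $n,n'\ge n_1$. Let $\delta=\delta(n_2)$ be the minimum of $\delta(n)$ over $n\ge n_1$. Then $\delta(n)=\delta$ for all $n\ge n_1+n_2$.

Choose $X\in U_{n_2}$ with $\dim R(X)=\delta$, together with links $\xi^{(n)}$ for all $n\ge n_1$. We require that Step 3 hold for $(X,Y,\xi^{(n)})$ when $Y\in U_n$ is general. These are countably many nonempty open conditions, so they can be met over $\mathbb C$.

Take general $Y\in U_n$ and $Y'\in U_{n'}$, where $n,n'\ge n_1$. Link them to $X$ by $\xi^{(n)}$ and $\xi^{(n')}$, and to each other by an arbitrary link $\eta$. By Step 1, the compatible triples form a space of dimension at least $\delta$. By Step 3, this space injects into $R(X)$. Hence each $z\in R(X)$ extends to a compatible triple
$$(z,w,w')\in R(X)\oplus R(Y)\oplus R(Y').$$

The vector $w$ is the unique one that is $\xi^{(n)}$-compatible with $z$. So it does not depend on $Y'$ or $\eta$. Write $\sum w_j\pi_j'$ in the basis $1,f(Y),\dots,f(Y)^{n-1}$. Its coordinates uniquely solve a linear system whose coefficients are rational in $Y$. Thus $w=w^{(n)}(Y)$ for some $w^{(n)}\in E_n$, and likewise $w'=w^{(n')}(Y')$.

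Since $\eta$ was arbitrary, $q_{w,w'}=0$. By Step 2(b), all the $w^{(n)}$ are a single element $g_z\in C$. As $g_z(Y)\in R(Y)$ for all $n\ge n_1$, the form $g_z\,df$ is null. The linear map $z\mapsto g_z$ is injective by Step 3. Hence $\delta\le\dim V$.

Together with Proposition 6, this proves
$$\varepsilon(f)=\dim V\in\{0,1\}.$$

### Step 5. The three cases

Conditions 1, 2 and 3 each supply a nonzero null form: respectively $dg$, $dg/g$ and, by (2), a regular differential. Nonzero forms of these three kinds are never proportional. So each condition gives $\varepsilon(f)=1$, and the conditions are mutually exclusive.

Conversely, suppose that $0\ne\omega\in V$ and that $C$ is not elliptic. Then $W=\mathbb P^1$ by Theorem B. By partial fractions,
$$\omega=dg_0+\sum_{i\ge1}\gamma_i\,\frac{dg_i}{g_i},$$
where $g_i\in C$ and the $\gamma_i$ form a $\mathbb Z$-basis of the group generated by the residues of $\omega$. Taking traces gives
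$$d\operatorname{tr}g_0(X)+\sum_{i\ge1}\gamma_i\,d\log\det g_i(X)=0.$$
Restrict to a general line and take residues. The independence of the $\gamma_i$ shows that each $\det g_i(X)$ is constant. Hence $\operatorname{tr}g_0(X)$ is constant too.

By direct sums, these constants have the forms $\alpha_i^n$ and $n\alpha_0$ for large $n$. At least one of $g_0,g_1,\dots$ is nonscalar. So either $g_0-\alpha_0$ satisfies condition 1, or some $g_i/\alpha_i$ satisfies condition 2. ∎

## 7. Proof of Corollary C

Volčič [Vo] proved that, for noncomposite $g$, the polynomial $g-\tau$ is irreducible for all but finitely many $\tau\in\mathbb C$. Hence $g-t$ is an atom over $\overline{\mathbb C(t)}$, since a factorization would specialize. By (F3), (1) and Lemma 2, the centralizer of $g$ is $\mathbb C(g)$. Centralizers are commutative, so this is also the centralizer of $f$. Thus $\varepsilon(f)=\varepsilon(g)$.

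Suppose that $\phi(g)\,dg$ is a nonzero null form, with $\phi(T)\sim\gamma T^i$ at infinity. Let $h$ be the top homogeneous part of $g$. Replacing $X$ by $sX$ and letting $s\to\infty$ gives $\operatorname{tr}(h(X)^i\,dh_X)=0$.

The leading coefficient $u=\operatorname{lc}(h)$ is a nonconstant polynomial in the $x_{j,\alpha}$. Lemma 5, with $w=u^i$, gives $\theta(u^i\theta u)=0$ and $\theta u\ne0$. Choose linear coordinates in which $\theta=\partial/\partial\sigma$, and put $\ell=\deg_\sigma u\ge1$. Comparing degrees gives $i\ell+\ell-1=0$, so $i=0$.

Thus $\phi=\gamma+\psi$, with $\gamma\ne0$ and $\psi=O(1/T)$. For general $X$ and any $\xi$,
$$\gamma\operatorname{tr}dg_{sX}(\xi)=-\operatorname{tr}\big(\psi(g(sX))\,dg_{sX}(\xi)\big).$$
The left side is a polynomial in $s$, and the right side is $O(1/s)$. So both vanish. Since $g(0)=0$, the polynomial $g$ has trace zero on all large matrices, and hence on all matrices. It is therefore a sum of commutators [BK, Corollary 4.8].

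Conversely, suppose $g$ is a sum of commutators. Its image lies in $\mathfrak{sl}_n$, and is dense there for large $n$ by Theorem A. The image of $f$ then has closure $\overline{P(\mathfrak{sl}_n)}$, which has codimension $\varepsilon(f)=1$. ∎

## References

[AL] *Asymptotic L'vov–Kaplansky conjecture*, arXiv:2612.07291.

[Am] S. A. Amitsur, *Rational identities and applications to algebra and geometry*, J. Algebra 3 (1966).

[BCO] J. M. Ball, J. C. Currie, P. J. Olver, *Null Lagrangians, weak continuity, and variational problems of arbitrary order*, J. Funct. Anal. 41 (1981).

[Be] G. M. Bergman, *Centralizers in free associative algebras*, Trans. Amer. Math. Soc. 137 (1969).

[BK] M. Brešar, I. Klep, *Values of noncommutative polynomials, Lie skew-ideals and tracial Nullstellensätze*, Math. Res. Lett. 16 (2009).

[Bo] A. Borel, *On free subgroups of semi-simple groups*, Enseign. Math. 29 (1983).

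[BV] M. Brešar, J. Volčič, *Matrix evaluations of noncommutative rational functions and Waring problems*, arXiv:2401.11564.

[Co1] P. M. Cohn, *Centralisateurs dans les corps libres*, 1978.

[Co2] P. M. Cohn, *Free Ideal Rings and Localization in General Rings*, Cambridge University Press, 2006.

[DV] H. Derksen, J. Volčič, *Invariants of finite groups acting on (free) skew fields*, arXiv:2512.03223.

[HKV1] J. W. Helton, I. Klep, J. Volčič, *Geometry of free loci and factorization of noncommutative polynomials*, arXiv:1708.05378.

[HKV2] J. W. Helton, I. Klep, J. Volčič, *Factorization of noncommutative polynomials and Nullstellensätze for the free algebra*, arXiv:1907.04328.

[KRZ] A. Kanel-Belov, F. Razavinia, W. Zhang, *Bergman's centralizer theorem and quantization*, Comm. Algebra 46 (2018).

[KV] I. Klep, J. Volčič, *Commutators in free skew fields*, arXiv:2611.13357.

[Mi] N. Miasnikov, *Centralizers in free group algebras and nonsingular curves*, arXiv:1611.03555.

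[ML] L. Makar-Limanov, *Algebraically closed skew fields*, J. Algebra 93 (1985).

[MM] A. G. Myasnikov, N. A. Miasnikov, *Centralizers in free group algebras: the curve is always a line*, arXiv:2612.02789.

[Pr] C. Procesi, *The invariant theory of $n\times n$ matrices*, Adv. Math. 19 (1976).

[Sc] A. H. Schofield, *Representations of Rings over Skew Fields*, Cambridge University Press, 1985.

[Vo] J. Volčič, *Free Bertini's theorem and applications*, arXiv:1908.08948.
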